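\documentclass[11pt]{article}

\usepackage{amssymb,amsthm,amsmath,hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sh}{sh}

\allowdisplaybreaks

\begin{document}
\title{Finite-Time Collapse for Spherically Symmetric
Navier-Stokes-Poisson Equations with Degenerate Viscosity
Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We treat the free boundary problem for a spherically symmetric,
self-gravitating viscous gas in $\mathbb{R}^3$ without a solid core.
The pressure is $A\rho^\gamma$ and the viscosity coefficients are
proportional to $\rho^\theta$. For $1<\gamma\leq\frac43$ and
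$1-\frac\gamma2<\theta<\frac43$, we prove that every solution with
negative energy breaks down in finite time, whatever the shape of
the data. For positive initial density and Bresch-Desjardins
viscosities with $\frac34\leq\theta\leq1$, the breakdown is a blow-up
of the density. If moreover $\theta=1$ and $\gamma=\frac43$, the
Chandrasekhar mass is the exact threshold for global regularity, and
each singular solution concentrates at least this mass at the center.
For $\theta\geq\frac43$, viscosity prevents concentration of mass in
finite time.
\end{abstract}

\section{Introduction.}
A ball of viscous gas, held together by its own gravity and
surrounded by vacuum, is described in Eulerian coordinates by
\begin{equation}\label{E-euler}
\left\{\begin{array}{l}
\partial_t\rho+\dv(\rho\vec u)=0,\\[1mm]
\rho(\partial_t\vec u+\vec u\cdot\nabla\vec u)+\nabla P
=\dv\big(\mu(\nabla\vec u+\nabla\vec u^{\top})\big)
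+\nabla(\lambda\dv\vec u)-\rho\vec f
\end{array}\right.
\end{equation}
in $\{\vec\xi\in\mathbb{R}^3:|\vec\xi|<b(t)\}$. We deal with
spherically symmetric motions. Thus, with $r=|\vec\xi|$,
$$
\rho=\rho(r,t),\qquad \vec u=u(r,t)\frac{\vec\xi}{r},\qquad
\vec f=\frac{G\vec\xi}{r^3}\int_0^r\rho(r',t)r'^2dr',\qquad G>0 .
$$
The initial data are $(\rho_0,\vec u_0,b_0)$. The boundary moves with
the gas and is free of stress:
\begin{equation}\label{E-bc}
b'(t)=u(b(t),t),\qquad
\big(2\mu u_r+\lambda\dv\vec u-P\big)\big|_{r=b(t)}=0 .
\end{equation}
The pressure and the viscosity coefficients are
$$
P=A\rho^\gamma,\qquad\mu=c_1\rho^\theta,\qquad\lambda=c_2\rho^\theta,
$$
where we always suppose $A>0$, $\gamma>1$, $c_1>0$ and
$\eta:=c_2+\frac23c_1>0$.

Let $x=\int_0^r\rho r'^2dr'\in[0,M]$ be the Lagrangian coordinate,
$M$ being the total mass. (All masses and energies are divided by
$4\pi$.) Then $r_t=u$, and (\ref{E-euler}) becomes
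\begin{equation}\label{E-lag}
\left\{\begin{array}{l}
\rho_t=-\rho^2(r^2u)_x,\\[1mm]
u_t=r^2\big((2\mu+\lambda)\rho(r^2u)_x-P\big)_x-4ru\mu_x-Gx/r^2,\\[1mm]
r^3=3\int_0^x\rho^{-1}dx'.
\end{array}\right.
\end{equation}
From now on a subscript $t$ is a derivative at fixed $x$. We write
$\partial_r=\rho r^2\partial_x$, $dV=r^2dr=\rho^{-1}dx$, and
$$
\dv\varphi=\varphi_r+\frac{2\varphi}r,\qquad
\sh\varphi=\varphi_r-\frac\varphi r,\qquad
|\nabla u|^2=u_r^2+\frac{2u^2}{r^2}.
$$
The total energy is $E=K+U-W$, where
$$
K=\frac12\int u^2dx,\qquad U=\frac1{\gamma-1}\int P\,dV,\qquad
W=G\int\frac xr\,dx .
$$

Wei-Zhang-Fang \cite{WZF} proved that the stationary state of such a
gas around a solid core is asymptotically stable, and proposed the
problem without a core. Their basic hypothesis is $\gamma>\frac43$ in
three dimensions. Under the same hypothesis, stability results
without a core were obtained by Zhang-Fang \cite{ZF} and Luo-Xin-Zeng
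\cite{LXZ}, and global classical solutions with large data by
Wang-Zhang-Zhu \cite{WZZ1,WZZ2}. For $\gamma\leq\frac43$ one expects
gravity to win, so that a bound star collapses in finite time. As far
as we know, finite-time collapse has been established only for
specially constructed solutions and small perturbations of them,
mostly without viscosity. Our purpose is to give a criterion for
general data.

The obstacle can be seen in the virial identity
\begin{equation}\label{E-virial}
\frac d{dt}\int ru\,dx=E+K-(4-3\gamma)U-3\eta\int\rho^\theta\dv u\,dV .
\end{equation}
The kinetic energy enters with the wrong sign, so the usual convexity
argument fails in dimension three. We localize (\ref{E-virial}) to
the ball of radius $R\sim|E|^{-1}$ and pay for the kinetic energy
there with the viscous dissipation. This shows that $|E|$ must double
within a time of order $|E|^{-\delta}$, and these times are summable.

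However, the degenerate dissipation does not control the kinetic
energy of thin dense shells when $\theta<1$, nor that of fast dilute
gas when $\theta>1$. Moreover $K$, $U$ and $W$ have no \textit{a
priori} bound in terms of $E$. We therefore change the virial
functional in two ways. The velocity is truncated at the scale of the
escape velocity. In addition, the multiplier is given a negative
divergence where the pressure far exceeds the weight of the overlying
gas. The second change produces a new coercive term, which absorbs
the errors created by the first.

To formulate the assumptions, recall that for
$\frac65<\gamma\leq\frac43$ the Hardy-Littlewood-Sobolev and H\"older
inequalities give
\begin{equation}\label{E-HLS}
W\leq C_*\,m^{\frac{5\gamma-6}{3(\gamma-1)}}\,U^{\frac1{3(\gamma-1)}}
\end{equation}
for every radial density of mass $m$. Let $C_*$ be the best constant.
If $\gamma=\frac43$, then $M_c=C_*^{-3/2}$ is the Chandrasekhar mass,
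cf.\ \cite{LY}. If $\frac65<\gamma<\frac43$, the function
$U\mapsto U-C_*M^{\frac{5\gamma-6}{3(\gamma-1)}}U^{\frac1{3(\gamma-1)}}$
attains its maximum at one point $U_*>0$, and the maximum equals
$(4-3\gamma)U_*$. We shall use the following conditions.
\begin{description}
\item[(A1)] $1<\gamma\leq\frac43$ and $1-\frac\gamma2<\theta<\frac43$.
\item[(A2)] Either (a) $E(0)<0$, or (b) $\frac65<\gamma<\frac43$,
$E(0)<(4-3\gamma)U_*$ and $U(0)>U_*$.
\item[(A3)] For some $\alpha\in(0,\frac14]$, $\rho_0\in C^{1+\alpha}$
and $\vec u_0\in C^{2+\alpha}$ on $\{|\vec\xi|\leq b_0\}$,
$\min\rho_0>0$, and the stress condition in (\ref{E-bc}) holds at
$t=0$.
\end{description}
Put $\Lambda(t)=-E(t)$ in case (a) and
$\Lambda(t)=(4-3\gamma)U_*-E(t)$ in case (b). Put also
$Y(t)=\int\rho^\theta dV$.

\begin{defn}
A spherically symmetric solution of (\ref{E-euler})-(\ref{E-bc}) on
$[0,T)$ is called regular if $b$ is positive and $C^1$, if $\rho$,
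$\vec u$ and the first derivatives of $\vec u$ are continuous for
$|\vec\xi|\leq b(t)$, and if $\rho$ is positive and $C^1$ and
$\nabla^2\vec u$ is continuous for $|\vec\xi|<b(t)$.
\end{defn}

The density may vanish on the boundary at any rate, so the physical
vacuum is included. Our results are the following.

\begin{thm}[Finite Lifespan]\label{T1}
Assume (A1) and (A2). If a regular solution exists on $[0,T)$, then
$T<\infty$. More precisely,
\begin{equation}\label{E-life}
T-t\leq C\Lambda(t)^{-\delta},\qquad 0\leq t<T .
\end{equation}
Here $\delta>0$ depends only on $\gamma,\theta,c_1,c_2$. The constant
$C$ depends in addition on $A$, $G$, $M$, $\Lambda(0)$ and, if
$\theta>1$, on $Y(0)$.
\end{thm}

Data satisfying (A3) generate a unique regular solution with positive
density on a maximal interval $[0,T^*)$; see Theorem \ref{T-local}.

\begin{thm}[Collapse]\label{T2}
Let $1<\gamma\leq\frac43$, $\frac34\leq\theta\leq1$ and
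$c_2=2(\theta-1)c_1$. Under (A2) and (A3),
$$
T^*<\infty\qquad\text{and}\qquad
\limsup_{t\to T^*}\|\rho(\cdot,t)\|_{L^\infty}=\infty .
$$
If $\theta=1$ and $\gamma>\frac65$, then also
$\limsup_{t\to T^*}W(t)=\infty$.
\end{thm}

\begin{thm}[Critical Mass]\label{T3}
Let $\gamma=\frac43$, $\mu=c_1\rho$ and $\lambda=0$, and consider
data satisfying (A3).
\begin{description}
\item[(i)] $T^*<\infty$ if and only if $E(t)<0$ for some
$t\in[0,T^*)$.
\item[(ii)] If $M\leq M_c$, every solution is global. For every
$M>M_c$ there are data of mass $M$ with $T^*<\infty$.
\item[(iii)] If $T^*<\infty$, then $E(t)\to-\infty$ as $t\to T^*$,
and
\begin{equation}\label{E-conc}
\liminf_{t\to T^*}\int_{\{r<\varepsilon\}}\rho\,dV\geq M_c
\qquad\text{for every }\varepsilon>0 .
\end{equation}
\end{description}
\end{thm}

\begin{rem}
Condition (A2) is open in the energy topology. It requires neither an
inward velocity nor closeness to any profile, and the viscosity
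constants may be arbitrarily small or large. For $\gamma<\frac43$ it
is met by data of every mass (Proposition \ref{P-data}).
\end{rem}

\begin{rem}
The two bounds on $\theta$ have the following meaning. A star of
radius $R$ which contracts against viscosity alone needs a time of
order $R^{4-3\theta}$. Accordingly, for $\theta\geq\frac43$ neither
the energy nor the mass can concentrate in finite time (Proposition
\ref{P-large}). In a thin self-gravitating shell of radius $R$ one
has $P\sim R^{-4}$. Its viscous time $\rho^{1-\theta}R^2$ tends to
zero with $R$ exactly when $\theta>1-\frac\gamma2$.
\end{rem}

\begin{rem}
Two questions are left open. First, we prove nothing for
$\theta\leq1-\frac\gamma2$, which includes constant viscosity and the
hard sphere exponent $\theta=\frac{\gamma-1}2$, nor for the inviscid
system. Second, outside the class of Theorem \ref{T2} we show that a
singularity occurs but do not identify it; an interior vacuum might
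form first.
\end{rem}

Let us describe the related literature. For the Euler-Poisson system,
collapsing solutions were found by Goldreich-Weber \cite{GW} for
$\gamma=\frac43$, and by Guo-Had\v zi\'c-Jang \cite{GHJ1,GHJ2} and
Guo-Had\v zi\'c-Jang-Schrecker \cite{GHJS1} for
$1\leq\gamma<\frac43$. The radial stability of the isothermal
self-similar collapse is proved in \cite{GHJS2}. With viscosity, Yuen
\cite{Yuen} gave explicit pressureless blow-up solutions, and
Jang-Tice \cite{JT} proved the instability of Lane-Emden stars for
$\frac65<\gamma<\frac43$. The non-existence theorems of \cite{MP,Xin}
come from the behavior of the velocity at vacuum, not from collapse.
In the opposite direction, Chen-He-Wang-Yuan \cite{CHWY} and
Cheng-Cheng-Lin \cite{CCL} obtained global inviscid solutions without
concentration at the origin, for small mass or inside the potential
well. Expanding viscous stars are studied in \cite{Cao}.

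Several ideas below are borrowed. Blow-up from negative energy goes
back to Levine \cite{Levine} and Glassey \cite{Glassey}, the
localized virial to Ogawa-Tsutsumi \cite{OT}, and the potential well
to Payne-Sattinger \cite{PS}. Estimating the pressure with a
multiplier of prescribed divergence is classical, see Lions
\cite{Lions}. The concentration argument for (\ref{E-conc}) is
modelled on Merle-Tsutsumi \cite{MT}. The continuation lemmas use the
Bresch-Desjardins entropy \cite{BD} and $L^p$ estimates of the
velocity and the effective velocity, in the spirit of
\cite{MV,Haspot,CZZ}.

Section \ref{S2} collects the facts about the energy. Theorem
\ref{T1} is proved in Section \ref{S3}, and Theorems \ref{T2} and
\ref{T3} in Section \ref{S4}.

\section{The potential energy}\label{S2}
Define
$$
a(u,\varphi)=\int\rho^\theta\Big(\eta\dv u\dv\varphi
+\frac43c_1\sh u\,\sh\varphi\Big)dV,\qquad D=a(u,u).
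$$
Since $\eta,c_1>0$, the dissipation $D$ is comparable to
$\int\rho^{\theta-1}|\nabla u|^2dx$. Hence, for any $F\geq0$,
\begin{equation}\label{E-CS}
\int F|\nabla u|\,dx\leq C\sqrt D\,
\Big(\int\rho^{1-\theta}F^2dx\Big)^{\frac12}.
\end{equation}

\begin{lem}
For a regular solution and any $\varphi\in C^1([0,b(t)])$ with
$\varphi(0)=0$,
\begin{equation}\label{E-weak}
\int u_t\varphi\,dx=\int P\dv\varphi\,dV
-G\int\frac{x\varphi}{r^2}dx-a(u,\varphi).
\end{equation}
Moreover $E'=-D$ and, if $\theta>1$,
\begin{equation}\label{E-Y}
\Big|\frac d{dt}\sqrt Y\Big|\leq\frac{\theta-1}{2\sqrt\eta}\sqrt D .
\end{equation}
\end{lem}
\begin{proof}
Let $S=2\mu u_r+\lambda\dv u=\rho^\theta(\eta\dv u+\frac43c_1\sh u)$.
The second equation in (\ref{E-lag}) reads
$$
u_t=r^2(S-P)_x+4r^2\mu\Big(\frac ur\Big)_x-\frac{Gx}{r^2}.
$$
Multiply by $\varphi$ and integrate by parts. The boundary terms
vanish by (\ref{E-bc}), and $\dv\varphi-3\varphi/r=\sh\varphi$. This
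gives (\ref{E-weak}). Since $U'=-\int P\dv u\,dV$ and
$W'=-G\int xur^{-2}dx$, the choice $\varphi=u$ gives $E'=-D$.
Finally, $Y'=-(\theta-1)\int\rho^\theta\dv u\,dV$, and (\ref{E-Y})
follows from the Cauchy-Schwarz inequality.
\end{proof}

\begin{prop}\label{P-neg}
Let $\gamma\leq\frac43$ and assume (A2). Then $\Lambda>0$,
$\Lambda'=D$, and
\begin{equation}\label{E-neg}
3\int P\,dV-W\leq-\Lambda-K\qquad\text{on }[0,T).
\end{equation}
\end{prop}
\begin{proof}
The left side of (\ref{E-neg}) equals $E-K-(4-3\gamma)U$, which
settles case (a). In case (b), if $U(t)=U_*$ at some time, then
(\ref{E-HLS}) gives $E(t)\geq(4-3\gamma)U_*>E(0)$. This is
impossible, so $U(t)>U_*$ by continuity, and (\ref{E-neg}) follows.
\end{proof}

\begin{prop}\label{P-data}
Suppose that $1<\gamma<\frac43$ and $M>0$, or that $\gamma=\frac43$
and $M>M_c$. Then there are data of mass $M$ which satisfy (A3) and
$E(0)<0$.
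\end{prop}
\begin{proof}
The dilation $\rho\mapsto l^3\rho(l\,\cdot)$ preserves the mass and
multiplies $U$ by $l^{3(\gamma-1)}$ and $W$ by $l$. So for
$\gamma<\frac43$ we get $U<W$ by taking $l$ large. If $\gamma=\frac43$
and $M>M_c$, the definition of $M_c$ provides a density of some mass
$m$ with $W>(m/M)^{2/3}U$. Multiplied by $M/m$, it has mass $M$ and
$U<W$.

In both cases, by approximation in $L^1\cap L^{4/3}$, we may take
$\rho_0$ smooth and positive on a closed ball. With $u_0(b_0)=0$, the
stress condition only prescribes $u_0'(b_0)$. It can thus be
satisfied with arbitrarily small $K(0)$.
\end{proof}

\begin{prop}\label{P-large}
If $\theta\geq\frac43$, every regular solution satisfies
$K+U+W+Y\leq Ce^{Ct}$. In particular,
$\int_{\{r<\varepsilon\}}\rho\,dV\leq Ce^{Ct}\varepsilon^{3-3/\theta}$.
\end{prop}
\begin{proof}
The case $\gamma=\frac43$ of (\ref{E-HLS}) gives
$W\leq C\int\rho^{4/3}dV\leq C_1(M+Y)$. So $H=E+2C_1(M+Y)$ is at
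least $K+U+C_1(M+Y)$. By (\ref{E-Y}),
$H'\leq-D+C\sqrt{YD}\leq CH$. Gronwall's and H\"older's inequalities
finish the proof.
\end{proof}

\section{Finite Lifespan}\label{S3}
In this section (A1) and (A2) hold. Fix $\epsilon\in(0,\frac14)$ and
a level $\bar\Lambda\geq\Lambda(0)$. Constants $C$ may depend on the
physical parameters, $M$, $\Lambda(0)$ and $\epsilon$, but not on
$\bar\Lambda$ or $t$. The exponent $\delta\in(0,1]$ may decrease from
line to line.

Set
$$
\sigma=\frac{1+\theta-\gamma}\gamma,\qquad
s=\frac{1-\theta}\gamma,\qquad
k=\max\{1,3-4\sigma\},\qquad\kappa=k+4\sigma-3 .
$$
Up to constant factors, $\rho^{1+\theta}=P^{1+\sigma}$ and
$\rho^{1-\theta}=P^s$. Since $1-\frac\gamma2\geq\gamma-1$, (A1) gives
\begin{equation}\label{E-par}
\sigma>0,\qquad s<\tfrac12,\qquad s+\sigma<1,\qquad
1\leq k<3,\qquad\kappa\geq0 .
\end{equation}
Note that $\sigma<1$ when $\theta\leq1$. The functional is built from
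three ingredients.

\medskip
\noindent\textit{Localization.} Choose $l=l(\epsilon)\in(0,1)$ and a
smooth non-increasing function $\omega_0$ with $\omega_0=1$ on
$[0,l]$, $\omega_0=0$ on $[1,\infty)$ and
$|r\omega_0'(r)|\leq\frac\epsilon2$. Put
$$
R=\frac{GM^2}{\epsilon l\bar\Lambda},\qquad\omega=\omega_0(r/R)^2 .
$$
Then $R\leq R_0:=GM^2/(\epsilon l\Lambda(0))$, and
\begin{equation}\label{E-omega}
|r\omega_r|\leq\epsilon\sqrt\omega,\qquad
G\int(1-\omega)\frac xr\,dx\leq\epsilon\bar\Lambda .
\end{equation}

\noindent\textit{Truncation of the velocity.} Put $N=4\sqrt{GM}$,
$z=\sqrt r\,u/N$ and $\beta=(1+z^2)^{-1}$. Then
\begin{equation}\label{E-beta}
1\leq\beta+z^2,\qquad GM\int\frac{z^2}r\,dx=\frac K8,\qquad
|r\beta_r|\leq C\beta\min\{|z|,1\}\,r^{\frac32}|\nabla u| .
\end{equation}

\noindent\textit{Correction in the dense region.} Let $y=Pr^4$, and
let $\chi$ be a smooth non-decreasing function with $\chi=0$ on
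$[0,1]$ and $\chi=1$ on $[2,\infty)$. Fix $L\geq\max\{1,2GM^2\}$ with
$L^{-\sigma}R_0^\kappa\leq\epsilon/M$. Writing $\chi$ for
$\chi(y/L)$, define
$$
g=\begin{cases}\chi^2r^kP^{-\sigma},&\sigma<1,\\
0,&\sigma\geq1,\end{cases}
\qquad\Gamma(x,t)=\int_0^xg\,dx',\qquad Q=\int\omega\beta Pg\,dx .
$$
On the support of $g$ we have $y\geq L$. Since $r$ increases with
$x$, it follows that
\begin{equation}\label{E-g}
0\leq g\leq\frac\epsilon Mr^3,\qquad0\leq\Gamma\leq\epsilon r^3
\qquad\text{for }r\leq R .
\end{equation}

Now put
$$
w=\omega\Big(1-\frac\Gamma{r^3}\Big),\qquad\varphi=rw\beta,\qquad
J(t)=N\int w\sqrt r\,\arctan z\,dx .
$$
Clearly $|J|\leq C$. The function $g$ vanishes near $r=0$ and where
$\rho$ is small, so $J$ is $C^1$ and $\varphi$ is admissible in
(\ref{E-weak}). As $\partial_u(N\sqrt r\arctan z)=r\beta$, we obtain
\begin{equation}\label{E-J}
J'=I_1+I_2+I_3+I_4,
\end{equation}
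where
$$
I_1=\int P\dv\varphi\,dV,\qquad I_2=-G\int\frac xr\,w\beta\,dx,\qquad
I_3=-a(u,\varphi),
$$
$$
I_4=N\int w_t\sqrt r\,\arctan z\,dx
+\frac{N^2}2\int\frac wr\,z(\arctan z+z\beta)\,dx .
$$
From $\Gamma_r=\rho r^2g$ we find
\begin{equation}\label{E-div}
\dv\varphi=\omega\beta(3-\rho g)
+\Big(1-\frac\Gamma{r^3}\Big)r(\omega\beta)_r,\qquad
\sh\varphi=\dv\varphi-3w\beta .
\end{equation}
The errors in the next four lemmas are measured by
$$
\mathcal R=R^\delta\Big(D+\sqrt{D(1+K+Q)}\Big).
$$

\begin{lem}\label{L-I1}
$I_1\leq3\int P\,dV-Q+C\mathcal R$.
\end{lem}
\begin{proof}
Since $\omega_r\leq0$ and $\omega\beta\leq1$, (\ref{E-div}) gives
$$
I_1\leq3\int P\,dV-Q+\int\omega P\rho^{-1}|r\beta_r|\,dx .
$$
By (\ref{E-beta}) and (\ref{E-CS}), the last integral is at most
$C\sqrt{DX}$, where
$$
X=\int\omega\beta\min\{z^2,1\}P^{1-\sigma}r^3dx .
$$
Let $\sigma<1$. Where $y\geq2L$ we have $P^{1-\sigma}r^3=r^{3-k}Pg$.
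Where $y\leq2L$ we have $P^{1-\sigma}r^3\leq Cr^{4\sigma-1}$. Hence
$X\leq R^{3-k}Q+CR^{4\sigma}K$.

Let $\sigma\geq1$. Then $0<2\gamma-\theta\leq1$, and
$$
X\leq CR^3\int_{\{r<R\}}\rho^{2\gamma-\theta}dV
\leq CR^3\int_{\{r<R\}}(1+\rho)\,dV\leq CR^3 .
$$
In both cases $\sqrt{DX}\leq C\mathcal R$.
\end{proof}

\begin{lem}\label{L-I2}
$I_2\leq-W+\epsilon\bar\Lambda+\frac14(K+Q)$.
\end{lem}
\begin{proof}
We have $w\beta\geq1-(1-\omega)-z^2-\omega\Gamma r^{-3}$. By
(\ref{E-omega}) and (\ref{E-beta}),
$$
I_2\leq-W+\epsilon\bar\Lambda+\frac K8
+G\int\frac{\omega x\Gamma}{r^4}dx .
$$
The function $\omega r^{-4}$ is non-increasing in $x$. So Fubini's
theorem and (\ref{E-beta}) give
$$
G\int\frac{\omega x\Gamma}{r^4}dx
\leq\frac{GM^2}2\int\omega(\beta+z^2)\frac g{r^4}dx
\leq\frac{GM^2}{2L}Q+\frac{\epsilon GM}2\int\frac{z^2}rdx .
$$
Here we used $r^{-4}\leq P/L$ on the support of $g$ for the first
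term, and (\ref{E-g}) for the second. The right side is at most
$\frac Q4+\frac K8$.
\end{proof}

\begin{lem}\label{L-I3}
Let $Y_R=\int_{\{r<R\}}\rho^\theta dV$ and
$C_0=4(\eta+\frac43c_1)^{1/2}$. Then
$$
|I_3|\leq(3\sqrt\eta+C_0\epsilon)\sqrt{Y_RD}+C\mathcal R .
$$
\end{lem}
\begin{proof}
By (\ref{E-omega})-(\ref{E-g}) and (\ref{E-div}), both
$|\dv\varphi-3\omega\beta|$ and $|\sh\varphi|$ are bounded by
$$
4\epsilon+\omega\beta\rho g+CR^{\frac32}|\nabla u|,
$$
and both vanish for $r\geq R$. Since $\rho^{1+\theta}g\leq CPr^k$,
$$
\int\rho^\theta(\omega\beta\rho g)^2dV
\leq\int\omega\beta\rho^{1+\theta}g^2dx\leq CR^kQ .
$$
The triangle inequality now gives
$$
a(\varphi,\varphi)^{\frac12}\leq(3\sqrt\eta+C_0\epsilon)\sqrt{Y_R}
+CR^{\frac k2}\sqrt Q+CR^{\frac32}\sqrt D .
$$
It remains to use $|I_3|\leq\sqrt D\,a(\varphi,\varphi)^{1/2}$.
\end{proof}

The next lemma controls the kinetic terms.

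\begin{lem}\label{L-I4}
$|I_4|\leq\frac14(K+Q)+C\mathcal R$.
\end{lem}
\begin{proof}
By (\ref{E-omega}) and (\ref{E-g}),
$|w_t|\leq C\sqrt\omega\,|u|/r+\omega r^{-3}|\Gamma_t|$. Therefore
$|I_4|\leq C_2(B_1+B_2)$, where
$$
B_1=\int\sqrt\omega\,\frac{\min\{z^2,|z|\}}r\,dx,\qquad
B_2=\int\omega r^{-\frac52}|\Gamma_t|\,dx .
$$
Observe that on any set where $\rho^{1-\theta}r^2\leq CR^\delta$, the
contribution to $B_1$ is at most
\begin{equation}\label{E-good}
C\int\rho^{1-\theta}r^2\cdot\rho^{\theta-1}\frac{u^2}{r^2}dx
\leq CR^\delta D .
\end{equation}

\textit{Step 1: $B_1$ for $\theta>1$.} On $\{\rho\geq1,\ r<R\}$ we
use (\ref{E-good}). On $\{\rho<1,\ r<R\}$ we use
$|z|/r\leq C\sqrt r|\nabla u|$ and (\ref{E-CS}). This gives the bound
$$
C\sqrt D\Big(\int_{\{\rho<1,\,r<R\}}\rho^{2-\theta}r\,dV\Big)^{\frac12}
\leq CR^2\sqrt D .
$$
Thus $B_1\leq C\mathcal R$.

\textit{Step 2: $B_1$ for $\theta\leq1$.} Let
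$\mathcal S=\{rPg\geq L_1\}$, with $L_1$ to be chosen. For every
$\epsilon_1>0$,
$$
\sqrt\omega\,|z|\leq\epsilon_1z^2+C(\epsilon_1)\omega\beta .
$$
This is clear if $|z|\geq1/\epsilon_1$. Otherwise $\beta$ is bounded
below, and it follows from Young's inequality. So the contribution of
$\mathcal S$ to $B_1$ is at most
$2\epsilon_1N^{-2}K+C(\epsilon_1)L_1^{-1}Q$. We choose first
$\epsilon_1$ and then $L_1$ so that this is at most $(K+Q)/(4C_2)$.

Outside $\mathcal S$, either $y\leq2L$, or $\chi=1$ and
$P^{1-\sigma}r^{k+1}<L_1$. By the definition of $k$, it follows that
$P\leq Cr^{-4}$ or $P\leq Cr^{-2/(1-\sigma)}$. Since $s\geq0$,
$$
\rho^{1-\theta}r^2\leq C\big(r^{2-4s}+r^{2-\frac{2s}{1-\sigma}}\big).
$$
Both exponents are positive by (\ref{E-par}), so (\ref{E-good})
applies on $\{r<R\}\setminus\mathcal S$. Hence
$C_2B_1\leq\frac14(K+Q)+C\mathcal R$.

\textit{Step 3: $B_2$.} We may assume $\sigma<1$. The logarithmic
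time derivatives of $r$, $P$ and $y$ are bounded by $C|\nabla u|$, so
$|g_t|\leq C\chi r^kP^{-\sigma}|\nabla u|$. As $\omega r^{-5/2}$ is
non-increasing in $x$, Fubini's theorem and (\ref{E-CS}) give
\begin{equation}\label{E-B2}
B_2\leq M\int\omega r^{-\frac52}|g_t|\,dx
\leq C\sqrt D\Big(\int\omega\chi^2y^{s-2\sigma}
r^{2\kappa+1-4s}dx\Big)^{\frac12}.
\end{equation}
On the support of $\chi$ we have $y\geq1$. Using $s<\frac12$ and
$\beta^{-1}\leq\beta+2z^2$, we find there
$$
y^{s-2\sigma}\leq y^{\frac{1-\sigma}2}
\leq\beta y^{1-\sigma}+\beta^{-1}\leq2\beta y^{1-\sigma}+2z^2 .
$$
Since $Pg=\chi^2y^{1-\sigma}r^{\kappa-1}$ and $\kappa\geq0$, the last
integral in (\ref{E-B2}) is at most $CR^{2-4s}(Q+K)$. Thus
$B_2\leq C\mathcal R$.
\end{proof}

\begin{lem}\label{L-key}
At all times at which $\Lambda(t)\geq\bar\Lambda$,
\begin{equation}\label{E-key}
J'+(1-2\epsilon)\bar\Lambda\leq(3\sqrt\eta+C_0\epsilon)\sqrt{Y_RD}
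+C\bar\Lambda^{-\delta}D .
\end{equation}
\end{lem}
\begin{proof}
By (\ref{E-J}), Lemmas \ref{L-I1}-\ref{L-I4} and (\ref{E-neg}),
$$
J'+(1-\epsilon)\bar\Lambda+\frac12(K+Q)
\leq(3\sqrt\eta+C_0\epsilon)\sqrt{Y_RD}+C\mathcal R .
$$
Since $\bar\Lambda\geq\Lambda(0)$, Young's inequality gives
$C\mathcal R\leq\frac12(K+Q)+\epsilon\bar\Lambda+CR^\delta D$.
Finally, $R=C/\bar\Lambda$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{T1}.}
Fix $T'<T$. Put $\Lambda_j=(1+\epsilon)^j\Lambda(0)$. Let $t_j$ be
the first time in $[0,T']$ at which $\Lambda=\Lambda_j$, and let
$t_j=T'$ if there is none. Then $t_j=T'$ for large $j$. Put
$$
\xi_j=\big(\Lambda_j(t_{j+1}-t_j)\big)^{\frac12}.
$$
Since $\Lambda'=D$,
\begin{equation}\label{E-stage}
\int_{t_j}^{t_{j+1}}D\,dt\leq\epsilon\Lambda_j,\qquad
\int_{t_j}^{t_{j+1}}\sqrt D\,dt\leq\sqrt\epsilon\,\xi_j .
\end{equation}
If $\theta\leq1$, let $Y_j=M+R_0^3$; this bounds $Y_R$ because
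$\rho^\theta\leq1+\rho$. If $\theta>1$, let $Y_j=\max_{[0,t_j]}Y$.
Integrating (\ref{E-key}) with $\bar\Lambda=\Lambda_j$ over
$[t_j,t_{j+1}]$ and using $|J|\leq C$, we get
$$
(1-2\epsilon)\xi_j^2\leq(3\sqrt\eta+C_0\epsilon)
\sqrt{\epsilon Y_{j+1}}\,\xi_j+C\Lambda_j^{1-\delta}.
$$
Hence
\begin{equation}\label{E-xi}
\xi_j\leq\frac{3\sqrt\eta+C_0\epsilon}{1-2\epsilon}
\sqrt{\epsilon Y_{j+1}}+C\Lambda_j^{\frac{1-\delta}2}.
\end{equation}

\noindent\textbf{Claim.} For suitable $\epsilon$ and $\delta$, we
have $Y_j\leq C\Lambda_j^{1-\delta}$, where $C$ may depend on $Y(0)$
if $\theta>1$.

This is clear for $\theta\leq1$. For $\theta>1$, (\ref{E-Y}) and
(\ref{E-stage}) give
$\sqrt{Y_{j+1}}\leq\sqrt{Y_j}+\frac{\theta-1}{2\sqrt\eta}\sqrt\epsilon\,\xi_j$.
Inserting (\ref{E-xi}), we obtain
$$
\Big(1-\frac{\epsilon q_\epsilon}2\Big)\sqrt{Y_{j+1}}
\leq\sqrt{Y_j}+C\Lambda_j^{\frac{1-\delta}2},\qquad
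q_\epsilon=(\theta-1)\frac{3+C_0\epsilon/\sqrt\eta}{1-2\epsilon}.
$$
As $\epsilon\to0$, $q_\epsilon\to3(\theta-1)<1$. So we can fix
$\epsilon$ with $(1-\frac12\epsilon q_\epsilon)(1+\epsilon)^{1/2}>1$,
and then decrease $\delta$ so that
$$
\varrho:=\Big(1-\frac{\epsilon q_\epsilon}2\Big)
(1+\epsilon)^{\frac{1-\delta}2}>1 .
$$
The numbers $Z_j=\sqrt{Y_j}\,\Lambda_j^{-(1-\delta)/2}$ satisfy
$\varrho Z_{j+1}\leq Z_j+C$, so they are bounded. This proves the
Claim.

The Claim and (\ref{E-xi}) give $t_{j+1}-t_j\leq C\Lambda_j^{-\delta}$.
If $t_j\leq t<t_{j+1}$, summation yields
$$
T'-t\leq C\sum_{i\geq j}\Lambda_i^{-\delta}\leq C\Lambda(t)^{-\delta}.
$$
The constant does not depend on $T'$. Letting $T'\to T$, we obtain
(\ref{E-life}). \qed

\section{Further collapse results}\label{S4}
We use the following standard local result.

\begin{thm}[Local Result]\label{T-local}
Under (A3) there is a unique regular solution on some interval
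$[0,T_1]$ with $\min\rho>0$, $\vec u\in C^{2+\alpha,1+\alpha/2}$ and
$\nabla\rho\in C^{\alpha,\alpha/2}$. The time $T_1$ is bounded below
in terms of upper bounds for the norms in (A3), $1/\min\rho_0$, $b_0$
and $1/b_0$.
\end{thm}

It is obtained by contraction in the coordinates of the initial ball,
cf.\ \cite{Tani,Secchi}. Radial fields are curl free, so the problem
with coefficients frozen at $t=0$ has principal part
$\partial_t-(2c_1+c_2)\rho_0^{\theta-1}\Delta$ and a Robin boundary
condition for each component. The linear theory needed is thus the
scalar Schauder theory of \cite[Ch.~IV, \S5]{LSU}.

In the rest of the paper, $1<\gamma\leq\frac43$,
$\frac34\leq\theta\leq1$, $c_2=2(\theta-1)c_1$, and (A3) holds. Let
$T^*$ be the maximal existence time in the class of Theorem
\ref{T-local}. When $T^*$ is finite, the positive constants $c$, $C$
may depend on it and on the data.

Put $\nu=2c_1\theta$ and
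$h=u+2c_1r^2(\rho^\theta)_x=u+\nu\rho^{\theta-2}\rho_r$. By
(\ref{E-lag}),
\begin{equation}\label{E-h}
h_t=-r^2P_x-\frac{Gx}{r^2}
=-\frac{A\gamma}\nu\rho^{\gamma-\theta}(h-u)-\frac{Gx}{r^2}.
\end{equation}
Also $S=2c_1\rho^\theta(\theta\dv u-2u/r)=-2c_1r^{-2}(r^2\rho^\theta)_t$.
So (\ref{E-bc}) shows that $\rho_b=\rho|_{x=M}$ satisfies
\begin{equation}\label{E-rb}
(b^2\rho_b^\theta)'=-\frac A{2c_1}\rho_b^{\gamma-\theta}\,
(b^2\rho_b^\theta).
\end{equation}

For $p\geq2$, the quantity $a(u,|u|^{p-2}u)$ equals
$$
2c_1\int\rho^\theta|u|^{p-2}\Big((p-1)\theta u_r^2
-2p(1-\theta)u_r\frac ur+(4\theta-2)\frac{u^2}{r^2}\Big)dV .
$$
If $\theta=1$, the quadratic form is positive definite for all $p$.
If $\theta<1$, we take $p=\frac2{1-\theta}\geq8$. It is then positive
definite because
$p^2(1-\theta)^2=4<\frac{21}4\leq(p-1)\theta(4\theta-2)$. For these
$p$, (\ref{E-weak}) and Young's inequality give
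\begin{multline}\label{E-Lp}
\frac1p\frac d{dt}\int|u|^pdx
+c\int\rho^{\theta-1}|u|^{p-2}|\nabla u|^2dx\\
\leq Cp\int\rho^{2\gamma-\theta-1}|u|^{p-2}dx
+G\int\frac x{r^2}|u|^{p-1}dx,
\end{multline}
where $c$ and $C$ are independent of $p$ if $\theta=1$.

\begin{lem}\label{L-cont}
If $T^*<\infty$, then $\rho$ is unbounded on $[0,M]\times[0,T^*)$.
\end{lem}
\begin{proof}
Suppose that $\rho\leq C$.

\textit{Step 1: $L^p$ bounds.} We have $x\leq\min\{M,Cr^3\}$, so
$x/r$ and $x/r^2$ are bounded. Hence $W$, $K$ and $\int_0^{T^*}D\,dt$
are bounded, and so is $\int r\,dx$. By (\ref{E-Lp}),
$$
\frac d{dt}\|u\|_{L^p(dx)}^2\leq Cp+C\|u\|_{L^p(dx)} .
$$
By (\ref{E-h}), $|h(x,t)|\leq C+C\int_0^t|u(x,t')|dt'$. Therefore
\begin{equation}\label{E-sqrtp}
\|u\|_{L^p(dx)}+\|\rho^{\theta-2}\rho_r\|_{L^p(dx)}\leq C\sqrt p .
\end{equation}

\textit{Step 2: the radius and the lower bound of the density.} By
(\ref{E-rb}), $\rho_b\geq cb^{-2/\theta}$. Put $\psi=\rho^{-1/p}$ if
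$\theta<1$, and $\psi=\rho^{1/p}$ with $p\geq8$ if $\theta=1$. In
both cases (\ref{E-sqrtp}) says that
$\|\psi_r\|_{L^p(dV)}\leq Cp^{-1/2}$. Thus
\begin{equation}\label{E-psi}
|\psi(r)-\psi(b)|\leq Cp^{-\frac12}
\Big(\int_r^b(r')^{-\frac2{p-1}}dr'\Big)^{1-\frac1p}.
\end{equation}
Suppose that $b\geq2$ and $b-1\leq r\leq b$. If $\theta<1$, then
(\ref{E-psi}) gives $\psi\leq Cb^{2/(\theta p)}$. If $\theta=1$, it
gives $\psi\geq b^{-2/p}(c^{1/p}-Cp^{-1/2})\geq\frac12b^{-2/p}$ for a
fixed large $p$. In both cases $\rho\geq cb^{-2/\theta}$ on
$[b-1,b]$, so that
$$
cb^{3-\frac2\theta}\leq\int r\,dx\leq C .
$$
Hence $b\leq C$ and $\rho_b\geq c$. We now apply (\ref{E-psi}) on all
of $[0,b]$, enlarging $p$ if $\theta=1$, and obtain $\rho\geq c$.
Also $b\geq c$, since $\rho\leq C$.

\textit{Step 3: regularity.} For a fixed $p\geq8$, we have shown that
$\vec u$ and $\nabla\rho$ are bounded in $L^\infty_tL^p$. By
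(\ref{E-Lp}), $|u|^{p/2}$ is bounded in $L^2_tH^1$, so
$b'\in L^p(0,T^*)$ by the trace theorem. Use the variable
$\vec\zeta=\vec\xi/b(t)$ in the unit ball, and let $\partial_t$ be
taken at fixed $\vec\zeta$. Then $\rho\in L^\infty_tW^{1,p}$ and
$\partial_t\rho\in L^2_tL^2$, so $\rho$ is uniformly H\"older
continuous. The velocity solves
$$
\partial_t\vec u-\nu b^{-2}\rho^{\theta-1}\Delta\vec u
=F_1\nabla\vec u+F_0,
$$
$$
\partial_n\vec u+\frac{2(\theta-1)}\theta\vec u
=\frac A\nu\,b\,\rho_b^{\gamma-\theta}\,\vec\zeta
\qquad\text{on }|\vec\zeta|=1 .
$$
Here $|F_0|+|F_1|\leq C(1+|\vec u|+|b'|+|\nabla\rho|)$ is bounded in
$L^p$ of space-time, and $b\rho_b^{\gamma-\theta}\in W^{1,p}(0,T^*)$
by (\ref{E-rb}). The $W^{2,1}_p$ estimate for linear parabolic
equations \cite[Ch.~IV, \S9]{LSU} gives
$$
\|\vec u\|_{W^{2,1}_p}\leq C(1+\|\nabla\vec u\|_{L^\infty})
$$
on $[0,T']$, uniformly as $T'\to T^*$. Since $p>5$, we have
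$\|\nabla\vec u\|_{L^\infty}\leq\varepsilon\|\vec u\|_{W^{2,1}_p}
+C_\varepsilon\|\vec u\|_{L^p}$. So $\vec u$ is bounded in
$W^{2,1}_p$. As $\alpha<1-\frac5p$, both $\vec u$ and $\nabla\vec u$
are bounded in $C^{\alpha,\alpha/2}$.

The flow map is therefore uniformly bi-Lipschitz. Integrating
(\ref{E-h}) along particle paths shows that $h\vec\xi/r$, and with it
$\nabla\rho$, is bounded in $C^{\alpha,\alpha/2}$. Then $F_0$ and
$F_1$ are bounded in $C^{\alpha,\alpha/2}$, and the boundary datum is
Lipschitz in $t$. The Schauder estimate bounds $\vec u$ in
$C^{2+\alpha,1+\alpha/2}$ up to $T^*$. By Theorem \ref{T-local} the
solution extends beyond $T^*$, a contradiction.
\end{proof}

\begin{lem}\label{L-W}
Let $\theta=1$ and $\frac65<\gamma\leq\frac43$. If $T^*<\infty$, then
$W$ is unbounded on $[0,T^*)$.
\end{lem}
\begin{proof}
Suppose that $W\leq C$. Then $K+U\leq C$ and
$b\geq GM^2/(2W)\geq c$. Multiply (\ref{E-h}) by
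$h=u+\nu r^2\rho_x$ and integrate by parts. With
$P_b=A\rho_b^\gamma$, this gives
\begin{multline*}
\frac d{dt}\Big(\frac12\int h^2dx+U-W\Big)
+\frac{4A\nu}\gamma\int\big((\rho^{\frac\gamma2})_r\big)^2dV\\
=-P_bb^2b'+G\nu\int\rho^2dV-G\nu M\rho_b .
\end{multline*}
By (\ref{E-rb}), $b^2\rho_b$ is decreasing. Since
$P_bb^3=A(b^2\rho_b)^\gamma b^{3-2\gamma}$, we have
$$
-P_bb^2b'\leq-\frac1{3-2\gamma}(P_bb^3)' .
$$
The Gagliardo-Nirenberg inequality holds uniformly on balls of radius
at least $c$. Together with $U\leq C$, it gives
$$
\int\rho^2dV\leq C\Big(1+\int\big((\rho^{\frac\gamma2})_r\big)^2dV
\Big)^{\frac{3(2-\gamma)}{2\gamma}}.
$$
The exponent is less than $1$ because $\gamma>\frac65$. Integrating
in time, we get $\int h^2dx\leq C$, hence
$\int((\sqrt\rho)_r)^2dV\leq C$. It follows that
$\sqrt\rho\leq\sqrt{\rho_b}+Cr^{-1/2}$. As $\rho_b\leq Cb^{-2}$, we
conclude that
$$
\rho\leq\frac Cr,\qquad\frac x{r^2}\leq C .
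$$

In particular $\rho^{\gamma-1}+\rho^{2\gamma-2}\leq C(1+r^{-1})$. Now
(\ref{E-Lp}) with $p=4$ and Young's inequality give
$$
\frac d{dt}\int u^4dx+c\int\frac{u^4}{r^2}dx\leq C+C\int u^4dx .
$$
From (\ref{E-h}) and $-h^3(h-u)\leq u^4$ we obtain
$$
\frac d{dt}\int h^4dx\leq C+C\int(1+r^{-2})u^4dx+C\int h^4dx .
$$
By Gronwall's inequality, $\int(u^4+h^4)dx\leq C$. Hence
$(\rho^{1/4})_r$ is bounded in $L^4(dV)$. For
$r\leq r_1:=\min\{1,b\}$, H\"older's inequality yields
$\rho^{1/4}(r)\leq\rho^{1/4}(r_1)+C\leq C$. So $\rho$ is bounded,
which contradicts Lemma \ref{L-cont}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{T2}.}
Condition (A1) holds, so $T^*<\infty$ by Theorem \ref{T1}. Lemmas
\ref{L-cont} and \ref{L-W} give the remaining assertions. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{T3}.}
Suppose that $T^*<\infty$. H\"older's inequality gives
$x\leq C(Ur)^{3/4}$, that is, $x/r\leq CUx^{-1/3}$. By (\ref{E-CS})
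with $\theta=1$,
$$
|W'|\leq G\int\frac xr\,|\nabla u|\,dx\leq CU\sqrt D
\leq C\big(|E(0)|+W\big)\sqrt D .
$$
If $E$ were bounded below, then $D$ would be integrable on $(0,T^*)$.
By Gronwall's inequality $W$ would be bounded, contrary to Lemma
\ref{L-W}. Since $E$ is monotone, $E(t)\to-\infty$, and hence
$W(t)\to\infty$, as $t\to T^*$. Conversely, if $E(t_0)<0$, then
Theorem \ref{T1} applied from the time $t_0$ gives $T^*<\infty$. This
proves (i).

If $M\leq M_c$, then $W\leq U$ by (\ref{E-HLS}). So $E\geq0$, and the
solution is global by (i). Together with Proposition \ref{P-data},
this proves (ii).

Finally, let $T^*<\infty$, so that $M>M_c$, and fix $m\in(0,M_c)$.
Applying (\ref{E-HLS}) to the part $x\leq m$ of the gas, we get
$$
W\leq\Big(\frac m{M_c}\Big)^{\frac23}U+G\int_m^M\frac xr\,dx
\leq\Big(\frac m{M_c}\Big)^{\frac23}\big(E(0)+W\big)
+\frac{GM^2}{2r(m,t)} .
$$
Since $W(t)\to\infty$, it follows that $r(m,t)\to0$ as $t\to T^*$. As
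$m<M_c$ is arbitrary, (\ref{E-conc}) holds. \qed

\end{document}
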